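\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\makeatletter
\let\c@equation\c@subsection
\makeatother

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cG}{\mathscr G}
\newcommand{\cK}{\mathscr K}
\newcommand{\cL}{\mathscr L}
\newcommand{\cO}{\mathscr O}
\newcommand{\cX}{\mathscr X}
\newcommand{\cD}{\mathscr D}
\newcommand{\oo}{\mathfrak o}
\newcommand{\spl}{\mathrm{spl}}
\let\phi\varphi
\let\leq\leqslant
\let\geq\geqslant
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Hom}{Hom}
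\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pol}{pol}

\title{Points of bounded height on wound unipotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the rational points of bounded height on a wound unipotent group over a global function field, for every projective equivariant compactification. We also determine which unipotent groups over such a field have a smooth compactification.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The conjectures of V.~Batyrev, Yu.~Manin and E.~Peyre \cite{BM,Pey} describe how the geometry of a variety over a global field governs the heights of its rational points. For a smooth projective variety $X$ with a big line bundle $\cL$, the number of points of height at most $B$ outside an exceptional set should be of order
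\[ B^a(\log B)^{b-1}. \]
Here $a$, assumed positive, is the least number for which $a\cL+K_X$ lies in the closed cone of effective divisors, and $b$ is the codimension of the smallest face containing this class.

Much of the evidence comes from compactifications of linear groups. Over number fields, we refer to \cite{BT} for tori, to \cite{CLT1,CLT2} for vector groups, and to \cite{Sol} for recent results on solvable and semisimple groups. Over function fields, tori were treated by D.~Bourqui \cite{Bou}. These fields also carry groups with no counterpart in characteristic zero: the \emph{wound} unipotent groups, which contain no copy of $\G_a$. Their arithmetic was founded by J.~Oesterl\'e \cite{Oes}. All their groups of local points are compact, and their rational points may be finite in number or Zariski dense. O.~Overkamp and T.~Suzuki \cite{OS} proved that a commutative wound group without unirational subgroups has finitely many rational points; they report an independent proof by Z.~Rosengarten.

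When there are infinitely many points, the only general counting theorem we know is due to A.~Alfaraj \cite{Alf}. It concerns \emph{smooth} equivariant compactifications of forms of $\G_a^n$, under conditions on the boundary and on the characters which contribute to the main term. He notes that some wound groups have no smooth compactification, and that constructing one seems difficult in general.

Here we count points on all wound unipotent groups, with no condition on the singularities or on the boundary of the compactification. We also settle the existence problem for smooth compactifications, which turn out to be rare.

Let $F$ be a global field of characteristic $p$, with field of constants $\F_q$ and separable closure $k$. Let $G$ be a smooth connected wound unipotent $F$-group. Let $X$ be a projective variety containing $G$ as a dense open subset, to which the action by left translations extends. We fix a big line bundle $\cL$ on $X$ with an adelic metric, write $H$ for the corresponding height, with values in $q^{\Z}$, and put
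\[ Z(s)=\sum_{x\in G(F)}H(x)^{-s}. \]
The largest unirational subgroup $G_0$ of $G$ is commutative \cite[Theorem 1.5]{Ros}. For each power $Q$ of $p$, let $T_Q=\Res_{F^{1/Q}/F}\G_m$. We call
\[ \Phi=\varinjlim_Q\ \Hom_k(T_Q,G_0) \]
the module of \emph{cocharacters}; the limit is taken along the $p$-th power maps $T_{pQ}\to T_Q$. A non-zero $\phi\in\Phi$ determines a formal arc in $X$ centred on the boundary. We denote by $h(\phi)$ its intersection number with the $\mathbf Q$-divisor supported on the boundary which represents $\cL$ (see \ref{ss:coch} and \ref{ss:heights}). It is a positive rational number.

\begin{ithm}\label{th:main}
The group $\Phi$ is finite, and it is zero exactly when $G(F)$ is finite. Suppose that $\Phi\neq0$. Let $1/a$ be the minimum of $h$ on $\Phi\setminus\{0\}$, and let $b$ be the number of Galois orbits on which it is attained. Then $Z(s)$ converges for $\Re(s)>a$, is meromorphic for $\Re(s)>a/2$, and has a pole of order exactly $b$ at $s=a$.
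\end{ithm}

\begin{icor}\label{cor:main}
If $G(F)$ is infinite, then
\[ \#\{x\in G(F)\,;\ H(x)\leq B\}\asymp B^a(\log B)^{b-1}\qquad(B\to\infty). \]
\end{icor}

Corollary \ref{cor:asymp} gives an asymptotic formula with a power-saving error term. For instance, let $t\in F\setminus F^p$ and $c\in F^*$. The equation
\[ x_0^p+tx_1^p+\dots+t^{p-1}x_{p-1}^p=c\,x_{p-1} \]
has $\asymp B(\log B)^{b-1}$ solutions of naive height at most $B$, where $b$ is the number of irreducible factors of $T^{p-1}-c$ over $F$.

On a regular compactification the geometric description of $a$ and $b$ is recovered, once the variety is replaced by its smooth locus.

\begin{ithm}\label{th:reg}
Suppose that $G$ is commutative and $X$ is regular, and let $X^\circ$ be the smooth locus of $X$. Then $G(F)$ is infinite if and only if $X^\circ\neq G$. In that case $a$ is the least number such that $a\cL+K_{X^\circ}$ lies in the effective cone of $X^\circ$, and $b$ is the codimension of the smallest face containing this class.
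\end{ithm}

The group $U_Q=T_Q/\G_m$ is wound, and it is an open subset of $\PP^{Q-1}$. Our last result says that there are essentially no other wound groups with a smooth compactification, equivariant or not.

\begin{ithm}\label{th:smooth}
Let $F$ be any field of characteristic $p$ with $[F:F^p]=p$. Let $G$ be a smooth connected unipotent $F$-group, and $G_\spl$ its largest split subgroup. Then $G$ is a dense open subset of a smooth projective variety if and only if
\[ G/G_\spl\simeq\prod_i\Res_{F_i/F}\big(U_{Q_i}\otimes_FF_i\big) \]
for some finite separable extensions $F_i/F$ and some powers $Q_i$ of $p$.
\end{ithm}

The central step is to show that, at almost all places, the local points modulo the integral ones are indexed by cocharacters, as they are for a torus. This is close to the work of Overkamp and Suzuki \cite{OS}, who construct global N\'eron models and classify unirational wound groups, up to relative perfection, by finite Galois modules. We need explicit representatives and their heights, so we give a direct proof from Rosenlicht's theorem on moduli. Generalized Jacobians were applied to wound groups in \cite[\S10.3]{BLR} and by R.~Achet \cite{Ach}. The passage to $Z(s)$ uses the adelic Poisson formula for a height invariant under a compact open subgroup, as in \cite{BT,CLT1,CLT2}. The Euler products which result resemble those in D.~Wright's count of abelian extensions \cite{Wri}.

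\section{Groups, cocharacters, heights}

Until \ref{ss:heights}, and again in \S\ref{s:generic} and \S\ref{s:smooth}, $F$ is any field of characteristic $p$ with $[F:F^p]=p$. We fix $t\in F\setminus F^p$, a separable closure $k$ and an algebraic closure $\bar k$. The letter $Q$ denotes a power of $p$. Unipotent groups are smooth and connected, and commutative ones are written additively.

\subsection{Wound groups}\label{ss:wound}
We use the following results of Tits, for which see \cite[Appendix B]{CGP}.
\begin{enumerate}
\item[(a)] A unipotent group $G$ is wound if and only if every morphism $\A^1\to G$ is constant. It then remains wound over every separable extension.
\item[(b)] A non-trivial wound group has a non-trivial smooth connected central subgroup, killed by $p$, with wound quotient.
\item[(c)] A commutative wound group killed by $p$ is the kernel in some $\G_a^{n+1}$ of an additive polynomial $P$ whose principal part $P_0=\sum c_ix_i^{Q_i}$ has no non-trivial zero over $F$. Here $c_ix_i^{Q_i}$ is the term of highest degree in $x_i$.
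\item[(d)] For any unipotent $G$, the subgroup $G_\spl$ is normal, its formation commutes with separable extensions, and $G/G_\spl$ is wound.
\end{enumerate}
A unipotent group becomes split, hence an affine space, over a finite purely inseparable extension. Therefore $F[G]^*=F^*$, and $\Pic(G)$ is torsion.

\subsection{Expansions}\label{ss:exp}
An \emph{expansion} of $F$, or of a subfield of $k$ containing $F$, is an embedding $\tau$ into a field $\cK=\Omega((u))$, with $\Omega$ algebraically closed and $\tau(t)\in u+\Omega$. We regard $\cK$ as an algebra through $\tau$, and put $\cO=\Omega[[u]]$. The elements $1,t,\dots,t^{Q-1}$ form a basis of $\cO$ over $\cO^Q=\Omega[[u^Q]]$. We write $\pol(x)=\max(0,-\ord x)$ for the order of the pole of $x\in\cK$, and take the maximum over the entries for a vector.

The ring homomorphisms
\[ k\to k[u]/(u^Q),\qquad \sum_{i<Q}a_i^Qt^i\mapsto\sum_{i<Q}a_i^Q(t+u)^i, \]
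are compatible. Their limit $k\to k[[u]]\subset\bar k((u))$ is the \emph{generic expansion}; it commutes with $\Gal(k/F)$. We reserve for it the notation
\[ K=\bar k((u)),\quad O=\bar k[[u]],\quad K_Q=k^{1/Q}((u)),\quad O_Q=k^{1/Q}[[u]]. \]
These rings are always $k$-algebras through the generic expansion, and not through the constants.

\subsection{Cocharacters}\label{ss:coch}
For a commutative wound group $G$, put
\[ \Phi(G)=\varinjlim_Q\ \Hom_k(T_Q,G). \]
The transition maps are injective, since $T_{pQ}(k)\to T_Q(k)$ is bijective. Let $\phi:T_Q\to G$ be defined over a field $E\supset F$ for which $t$ is a $p$-basis. Then $T_Q(E)=(E^{1/Q})^*$, and we set
\[ \phi[x]=\phi(x^{1/Q})\in G(E)\qquad(x\in E^*). \]
This is a homomorphism in $\phi$ and in $x$, and it does not change when $Q$ is increased. In particular, each $\phi\in\Phi(G)$ gives a point $\phi[u]\in G(K)$.

\subsection{Boundary divisors}
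Let $G$ be unipotent, and let $X$ be a normal variety containing $G$ as a dense open subset, to which the left action extends. A \emph{boundary divisor} is a Cartier divisor supported on $X\setminus G$. If $X$ is projective, a point $x\in G(K)$ extends to an arc $\Spec O\to X$. We write $(x\cdot D)$ for the order on this arc of a local equation of the boundary divisor $D$.

\begin{prop}\label{p:div}
Every line bundle on $X$ has a positive power of the form $\mathcal O(D)$, with $D$ a boundary divisor. The space $H^0(X,\mathcal O(D))\subset F[G]$ is stable under left translations, and if it is non-zero then $D$ is effective. If $X$ is projective and $D$ is big, then $(x\cdot D)>0$ for all $x\in G(K)\setminus G(O)$.
\end{prop}

\begin{proof}
The first assertion holds because $\Pic(G)$ is torsion. As $G$ is smooth and connected, the inverse images of $D$ under the action and under the projection agree on the normal variety $G\times X$. So $H^0(X,\mathcal O(D))$ is a representation of $G$. If it is non-zero, it has a non-zero fixed vector, which is a constant function. Hence $D\geq0$.

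Let $D'$ be an ample boundary divisor. It is effective, and its complement is affine and stable under $G$. Orbits of unipotent groups in affine varieties are closed, so this complement is $G$. Thus $(x\cdot D')>0$ when $x\notin G(O)$. If $D$ is big, $mD-D'$ has a non-zero section for some $m>0$, and then $mD\geq D'$.
\end{proof}

\subsection{Heights}\label{ss:heights}
Now let $F$, $G$, $X$ and $\cL$ be as in Theorem \ref{th:main}. For a place $v$, we denote by $\oo_v$, $\pi_v$ and $q_v$ the ring of integers of $F_v$, a uniformizer and the size of the residue field. An adelic metric on $\cL$ is a family of locally constant norms with values in $q^\Z$, induced for almost all $v$ by a model of $(X,\cL)$.

The action of $G$ lifts to the normalization of $X$, and passing to it does not affect the heights on $G(F)$. So we assume that $X$ is normal. Write $\cL^{\otimes m}=\mathcal O(D)$ with $D$ a boundary divisor; the $\mathbf Q$-divisor $D/m$ is unique. With $1_D$ the canonical section, we put
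\[ H_v(x)=\|1_D(x)\|_v^{-1/m}\quad(x\in G(F_v)),\qquad h(\phi)=\frac1m\,(\phi[u]\cdot D). \]
The product $H=\prod_vH_v$ extends the height to $G(\A_F)$, and $h$ is Galois invariant.

Write $D=D'-D''$ with very ample boundary divisors, and let $(f_i')$ and $(f_i'')$ be bases of their spaces of sections. For $x\in G(K)$ we have
\begin{equation}\label{e:int}
(x\cdot D)=\min_i\ord f_i''(x)-\min_i\ord f_i'(x).
\end{equation}
For almost all $v$ and all $x\in G(F_v)$, the same formula with $\ord_v$ gives the local intersection number $(x\cdot D)_v$ on a model, and $H_v(x)=q_v^{(x\cdot D)_v/m}$.

\section{Points over the generic expansion}\label{s:generic}

In this section $G$ is a commutative wound group. We show that $G(K)/G(O)$ is finite and identify it with $\Phi(G)$.

\begin{lem}\label{l:pole}
Let $P$ be as in \ref{ss:wound}\,(c), let $Q=\max Q_i$, and put $\mu(x)=\max_iQ_i\pol(x_i)$. There is a finite set $\Lambda\subset F$ such that, for every expansion mapping $\Lambda$ into $\cO$ and every $x\in\cK^{n+1}$ with $\mu(x)>0$,
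\[ \pol P_0(x)>\max(0,\mu(x)-Q)\quad\text{and}\quad \mu(x)<\max\big(2Q,\ Q+\pol P(x)\big). \]
\end{lem}

\begin{proof}
Write $x_i=\sum_{j<Q/Q_i}t^jy_{ij}^{Q/Q_i}$. Expanding each $c_it^{jQ_i}$ in the basis $(t^l)_{l<Q}$ of $F$ over $F^Q$, we get
\[ P_0(x)=\sum_{l<Q}t^l\,(My)_l^Q \]
for a matrix $M$ over $F$. Since $P_0$ has no non-trivial zero over $F$, this matrix has a left inverse. Let $\Lambda$ contain the entries of both matrices and the coefficients of $P$.

Then $e=\pol(My)=\pol(y)$ satisfies $Qe\geq\mu(x)>0$. As the $t^l$ form a basis of $\cO$ over $\cO^Q$, we have $\pol P_0(x)>Q(e-1)$, which gives the first inequality. The other terms of $P(x)$ have poles of order at most $\mu(x)/p$. If $\mu(x)\geq2Q$, this is at most $\mu(x)-Q$, so $\pol P(x)=\pol P_0(x)>\mu(x)-Q$.
\end{proof}

\begin{prop}\label{p:finite}
\textup{(i)} For each $f\in F[G]$ there are a finite set $\Lambda\subset F$ and an integer $m$ such that $\pol f\leq m$ on $G(\cK)$, for every expansion mapping $\Lambda$ into $\cO$.

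\textup{(ii)} The group $G(K)/G(O)$ is finite.
\end{prop}

\begin{proof}
We use induction on the dimension. By \ref{ss:wound}, there is a non-trivial subgroup $C=\ker P$ with $G'=G/C$ wound. Since $G'$ is affine, the $C$-torsor $G\to G'$ induces a trivial $\G_a^{n+1}$-torsor. So $G$ is isomorphic to the subscheme of $G'\times\A^{n+1}$ given by an equation $P(x)=g$, with $g\in F[G']$. Assertion (i) now follows from Lemma \ref{l:pole}.

The map $G(O)\to G'(O)$ is surjective by Hensel's lemma, so it suffices to prove (ii) for $C$. Taking polar parts embeds $C(K)/C(O)$ in the set of vectors $x_i=\sum_{j=1}^{2Q}a_{ij}u^{-j}$, with $a_{ij}\in\bar k$, such that $P(x)\in O$. This condition is a finite system of polynomial equations in the $a_{ij}$. Give $a_{ij}$ the weight $Q/Q_i$. The equations have weight at most $Q$, and their parts of weight $Q$ express that $P_0(x)\in O$. By Lemma \ref{l:pole}, these parts have no common zero other than the origin. Hence the system has finitely many solutions.
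\end{proof}

\subsection{Truncation}\label{ss:trunc}
Let $F'/F$ be a finite extension splitting $G$. Then $G$ is a closed subgroup of the split commutative unipotent group $W=\Res_{F'/F}(G_{F'})$. The quotient $W'=W/G$ is split, and the projection $\theta:W\to W'$ is smooth and surjective. We identify $W$ and $W'$ with affine spaces, with the identity at the origin.

Consider an expansion under which the group laws, the inversions and $\theta$ have coefficients in $\cO$, and $\theta$ is smooth and surjective over $\cO$. The generic expansion is one. Put $G(\cO)=G(\cK)\cap W(\cO)$. By Hensel's lemma $\theta(W(\cO))=W'(\cO)$, so
\begin{equation}\label{e:classes}
G(\cK)/G(\cO)=\{x\in W(\cK)\,;\ \theta(x)\in W'(\cO)\}/W(\cO).
\end{equation}
Subtraction in $W$ is a polynomial map vanishing on the diagonal. So for each $m$ there is an $m'$, independent of the expansion, with the following property: if $\pol(x)\leq m$, and the coordinates of $x$ and $x'$ agree modulo $u^{m'}\cO$, then $x-x'\in W(\cO)$.

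\subsection{Maps from a punctured line}
Fix $Q$. Put $\nu(z)=t-z^Q$ and $Y=\Spec k[z,1/\nu]$. Let $J_N$ be the $k$-group of units of the algebra $k[\xi]/(\nu(\xi)^N)$, so that $J_1=T_Q$. There is a morphism $j:Y\to J_N$ given by $j(z)=\xi-z$.

Recall Rosenlicht's theorem \cite[Chap.~I, Theorem 1]{Ser}. Let $f$ be a rational map from a smooth projective curve over $\bar k$ to a commutative algebraic group, regular outside a finite set $\Sigma$. Then there is a modulus $\mathfrak m$ supported on $\Sigma$ such that $f$, extended additively to divisors, vanishes on the divisor of every function congruent to $1$ modulo $\mathfrak m$.

\begin{lem}\label{l:ros}
Let $V$ be a commutative unipotent $k$-group.

\textup{(i)} For every morphism $f:Y\to V$ there are $N$ and a $k$-homomorphism $\psi:J_N\to V$ such that $f-\psi\circ j$ extends to $\A^1$.

\textup{(ii)} If $\psi:J_N\to V$ is a homomorphism and $\psi\circ j$ extends to $\A^1$, then $\psi=0$.
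\end{lem}

\begin{proof}
(i) For a monic polynomial $g(\xi)$ prime to $\nu$, let $\sigma(g)$ be the sum of the values of $f$ at its roots. We have $\sigma(gg')=\sigma(g)+\sigma(g')$. By the theorem on symmetric functions, $\sigma$ is a $k$-morphism on the variety of such polynomials of a given degree. Apply Rosenlicht's theorem to $\PP^1$ and $\Sigma=\{t^{1/Q},\infty\}$. It gives $N\geq1$ such that $\sigma(g)=\sigma(g')$ whenever
\[ \deg g=\deg g',\qquad g\equiv g'\pmod{\nu^N},\qquad\deg(g-g')\leq\deg g-NQ. \]
We write $g\sim g'$ in this situation.

For $y\in J_N$, let $g_y$ be the polynomial of class $y$ which differs from $\xi^{2NQ}$ in degrees less than $NQ$ only. Then $g_yg_{y'}\sim g_{yy'}g_1$. Hence $\psi(y)=\sigma(g_y)-\sigma(g_1)$ is a $k$-homomorphism.

Next let $e_z$ be the polynomial of class $1$ which differs from $\xi^{2NQ}(\xi-z)$ in degrees less than $NQ$ only. Its coefficients are polynomials in $z$, and it is prime to $\nu$ for every $z$. From $(\xi-z)g_1^2\sim g_{j(z)}e_z$ we obtain
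\[ f(z)-\psi(j(z))=\sigma(e_z)-\sigma(g_1), \]
and the right-hand side is regular on $\A^1$.

(ii) The homomorphism $\psi$ is trivial on the scalars $\G_m$. So $\psi(j(z))=\psi(1-\xi/z)$ is regular at infinity, with value $0$. It thus defines a morphism $\PP^1\to V$, which must be zero. Since polynomials over $\bar k$ split into linear factors, $J_N(\bar k)$ is generated by the scalars and the $j(z)$.
\end{proof}

\begin{prop}\label{p:generic}
The map $\phi\mapsto\phi[u]$ is an isomorphism from $\Phi(G)$ onto $G(K)/G(O)$; in particular $\Phi(G)$ is finite. The class of a point of $G(K_Q)$ comes from $\Hom_k(T_Q,G)$.
\end{prop}

\begin{proof}
Let $z_Q\in O_Q$ be the constant series $t^{1/Q}$. The $k$-algebra map $k[z]\to O_Q$ with $z\mapsto z_Q$ sends $\nu$ to $u$, and induces an isomorphism $k[z]/(\nu)\simeq k^{1/Q}$. It therefore identifies $O_Q$ with the completion of $k[z]$ at $\nu$. Consequently $k[z,1/\nu]$ is dense in $K_Q$, and a function on $Y$ extends to $\A^1$ if and only if its value at $z_Q$ lies in $O$.

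The $Q$-th power of $j(z_Q)\in T_Q(K)$ is $u$, so $\phi[u]=\phi(j(z_Q))$. Injectivity follows from Lemma \ref{l:ros}\,(ii).

Let $x\in G(K)$. By \ref{ss:trunc}, it is congruent modulo $W(O)$ to a point of $W(K_Q)$ for some $Q$; if $x\in G(K_Q)$, we keep this $Q$. By density and \ref{ss:trunc} again, we may take this point of the form $f(z_Q)$, for a morphism $f:Y\to W$. Choose $\psi:J_N\to W$ as in Lemma \ref{l:ros}\,(i). As $\theta(f(z_Q))$ is integral, $\theta\circ f$ extends to $\A^1$, and hence so does $\theta\circ\psi\circ j$. By Lemma \ref{l:ros}\,(ii), $\theta\circ\psi=0$, so $\psi$ takes its values in $G$.

The kernel of $J_N\to J_1$ is an affine space, and $G$ is wound over $k$. Thus $\psi$ factors through some $\phi:T_Q\to G$. Finally $x-\phi[u]$ lies in $W(O)\cap G(K)=G(O)$.
\end{proof}

With Proposition \ref{p:div}, this shows that $h(\phi)>0$ for $\phi\neq0$. The next lemma will take care of non-commutative groups; compare \cite[Theorem 1.5]{Ros}. We say that a commutative wound group is \emph{generated by cocharacters} if their images generate it over $k$.

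\begin{lem}\label{l:comm}
Let $M$ be a wound group and $C$ a smooth connected central subgroup. If $M'=M/C$ is commutative, wound and generated by cocharacters, then $M$ is commutative.
\end{lem}

\begin{proof}
The commutator induces a biadditive morphism $\kappa:M'\times M'\to C$. For a cocharacter $\phi$ of $M'$, the map $y\mapsto\kappa(\phi(\cdot),y)$ is a homomorphism from $M'(k)$ to the finite group $\Phi(C)$. Its kernel has finite index, so it is Zariski dense in $M'$. Hence $\kappa$ vanishes on $\phi(T_Q)\times M'$ for every $\phi$, and $\kappa=0$.
\end{proof}

\section{Local points at the good places}

From here until \S\ref{s:reg} inclusive, $F$ is a global field. For each place $v$ we fix an extension to $k$. We shall use two theorems of Oesterl\'e: if $G$ is wound, then $G(F_v)$ is compact for all $v$ \cite[VI.2.1]{Oes}, and $G(\A_F)/G(F)$ is compact \cite[IV.1.3]{Oes}.

\begin{prop}\label{p:good}
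Let $G$ be commutative and wound, and let $E/F$ be a finite Galois extension over which all elements of $\Phi(G)$ are defined. Let $(f_i)$ be a finite family spanning a non-zero subspace of $F[G]$ stable under translations. There are a finite set $S$ of places and a smooth affine model $\cG$ of $G$ over the $S$-integers such that, for $v\notin S$:
\begin{enumerate}
\item[(i)] $G(F_v)$ is the disjoint union of the cosets $\phi[\pi_v]+\cG(\oo_v)$, where $\phi$ runs over the subgroup $\Phi(G)_v$ fixed by the decomposition group at $v$;
\item[(ii)] $\phi[\oo_w^*]\subset\cG(\oo_w)$ for all $\phi\in\Phi(G)$ and all places $w\mid v$ of $E$;
\item[(iii)] on the coset of $\phi$, one has $\min_i\ord_vf_i(x)=\min_i\ord f_i(\phi[u])$.
\end{enumerate}
\end{prop}

\begin{proof}
We enlarge $S$ finitely many times. Let $R$ be the ring of $S$-integers of $E$. We may assume that $E/F$ is unramified outside $S$ and that $t:\Spec R\to\A^1$ is \'etale. The generic expansion then restricts to a map $R\to R[[u]]$. Evaluating the coefficients at a point $c\in(\Spec R)(\overline{\F}_q)$ gives an expansion $\tau_c$ of $E$. If $c$ lies over the place $w$, it identifies $\cK$ with the completion of the maximal unramified extension of $E_w$.

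We may also assume that $W$, $W'$ and $\theta$ extend over the $S$-integers, with $\theta$ smooth and surjective, and we take $\cG=\ker\theta$. Then \ref{ss:trunc} applies to every $\tau_c$.

\emph{An upper bound for the number of classes.} Put $N=\#\Phi(G)$. By Proposition \ref{p:finite}\,(i) and \ref{ss:trunc}, there are $m$ and $m'$ such that, for $S$ large and all $c$, each class in \eqref{e:classes} contains a point whose coordinates are Laurent polynomials with exponents between $-m$ and $m'$. The tuples $(x_0,\dots,x_N)$ of points of $W$ of this shape form an affine space over $R$. The conditions
\[ \theta(x_i)\in W'(\cO),\qquad x_i-x_j\notin W(\cO)\quad(i\neq j) \]
define a constructible subset, because the relevant coefficients are polynomials over $R$ in those of the $x_i$. Its generic fibre is empty by Proposition \ref{p:generic}. By Chevalley's theorem, its image in $\Spec R$ is finite. So we may assume that $G(\cK)/\cG(\cO)$ has at most $N$ elements for every $c$.

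\emph{The classes of the cocharacters.} Choose $Q$ such that all $\phi$ are defined on $T_Q$. For $S$ large, they extend to homomorphisms from the unit group scheme of $R[\xi]/(\xi^Q-t)$ to $\cG$. Since $\cO[\xi]/(\xi^Q-t)=\cO^{1/Q}$, we get $\phi[\cO^*]\subset\cG(\cO)$, and (ii) follows.

Given $f\in F[G]$, write $f\circ\phi\circ j=\nu^{-e}\sum_ig_iz^i$, with $g_i\in R$ for $S$ large. Under $\tau_c$, the point $\phi[u]$ is the value of $\phi\circ j$ at the constant $t(c)^{1/Q}$. Hence
\[ f(\phi[u])^Q=u^{-eQ}\sum_i\tau_c(g_i)^Q\,t(c)^i. \]
This is the specialization at $c$ of a fixed element of $R((u))$, namely the value of the left-hand side for the generic expansion. So, for almost all $c$, the order of $f(\phi[u])$ is the generic one. Apply this to the coordinates of $W$ and to the $f_i$. We find that $\phi\mapsto\phi[u]$ is injective from $\Phi(G)$ to $G(\cK)/\cG(\cO)$. By the upper bound, it is bijective.

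\emph{Conclusion.} Let $x\in G(F_v)$, let $w$ be the chosen place of $E$ above $v$, and take $c$ over $w$. As $\pi_v/u\in\cO^*$, there is a unique $\phi$ with $x-\phi[\pi_v]\in\cG(\oo_w)$. By uniqueness, $\phi$ is fixed by $\Gal(E_w/F_v)$. Conversely, $\phi[\pi_v]\in G(F_v)$ for every such $\phi$. This proves (i). For $S$ large, translations by $\cG(\cO)$ preserve the $\cO$-module spanned by the $f_i$. They therefore preserve $\min_i\ord f_i$, which gives (iii).
\end{proof}

We next reduce the counting problem to a commutative subgroup. The statement is in large part contained in \cite{OS,Ros}; we include the short deduction.

\begin{prop}\label{p:G0}
Let $G$ be wound, and let $G_0$ be the identity component of the Zariski closure of $G(F)$. Then $G_0(F)$ has finite index in $G(F)$. The group $G_0$ is commutative and generated by cocharacters, and it is the largest unirational subgroup of $G$. If $G$ is commutative, then $\Phi(G)=\Phi(G_0)$.
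\end{prop}

\begin{proof}
The group $G_0$ is smooth, connected and wound. Its rational points are dense in it and have finite index in $G(F)$.

Let $M$ be a commutative wound group, and $M_1$ the subgroup generated by its cocharacters. For $\phi$ defined over $E$, consider the composite
\[ \Res_{E/F}(T_Q\otimes_FE)\longrightarrow\Res_{E/F}(M_E)\xrightarrow{\ \Tr\ }M. \]
Over $k$, it is the sum of the conjugates of $\phi$. Hence $M_1$ is defined over $F$ and unirational. By Proposition \ref{p:good}, the image of $M(F_v)$ in $M/M_1$ consists of integral points for almost all $v$. It is compact for all $v$. So the image of $M(F)$ is discrete and relatively compact in $(M/M_1)(\A_F)$, hence finite. If $M(F)$ is dense, it follows that $M=M_1$.

By \ref{ss:wound}\,(b), Lemma \ref{l:comm} and induction on the dimension, every wound group with dense rational points is now commutative, generated by cocharacters, and unirational. This applies to $G_0$. Conversely, a unirational subgroup of $G$ has dense rational points, so it lies in $G_0$. When $G$ is commutative, this holds in particular for the subgroup generated by its cocharacters.
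\end{proof}

In particular $\Phi=\Phi(G_0)$ is zero exactly when $G(F)$ is finite. This is the first assertion of Theorem \ref{th:main}.

\section{The Fourier transforms of the height}

We keep the notation of Theorem \ref{th:main} and assume that $\Phi\neq0$.

\subsection{Invariance}
Let $\Gamma$ be a set of representatives of $G(F)/G_0(F)$. For $\gamma\in\Gamma$ we consider the function $x\mapsto H(\gamma x)$ on $G_0(\A_F)$. The functions $f_i'$, and likewise the $f_i''$, span a space stable under left translations. Thus $H_v(\gamma x)=H_v(x)$ for almost all $v$. Apply Proposition \ref{p:good} to $G_0$ and to the restrictions of these two families. By \eqref{e:int}, we obtain a finite non-empty set $S$ and a model $\cG$ of $G_0$ such that
\begin{equation}\label{e:Hv}
H_v(\gamma x)=q_v^{h(\phi)}\qquad\text{for }v\notin S,\ \gamma\in\Gamma,\ \phi\in\Phi_v,\ x\in\phi[\pi_v]+\cG(\oo_v).
\end{equation}

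Put $\mathbf K_v=\cG(\oo_v)$ for $v\notin S$. For $v\in S$, the functions $H_v(\gamma x)$ are locally constant on the compact group $G_0(F_v)$, so they are invariant under an open subgroup $\mathbf K_v$. Let $\mathbf K=\prod_v\mathbf K_v$. The group
\[ G_0(\A_F)/(G_0(F)+\mathbf K) \]
is compact and discrete, hence finite. We denote its character group by $\Xi$.

Choose the Haar measure $dx=\prod dx_v$ so that $\mathbf K_v$ has volume $1$ for $v\notin S$ and $G_0(\A_F)/G_0(F)$ has volume $1$. For $\chi\in\Xi$, put
\[ \hat H_\gamma(s;\chi)=\int_{G_0(\A_F)}H(\gamma x)^{-s}\chi(x)\,dx. \]
This integral is an Euler product. The factors at $v\in S$ are entire. By \eqref{e:Hv}, the factor at $v\notin S$ is
\begin{equation}\label{e:local}
\hat H_v(s;\chi)=1+\sum_{\phi\in\Phi_v\setminus\{0\}}\chi_v(\phi[\pi_v])\,q_v^{-sh(\phi)}.
\end{equation}
Taking $\chi=1$, we see that the integral converges absolutely for $\Re(s)>a$.

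\subsection{Hecke characters}
Let $\mathscr A$ be the set of Galois orbits in $\Phi\setminus\{0\}$. For $\alpha\in\mathscr A$, choose $\phi_\alpha\in\alpha$, let $F_\alpha$ be its field of definition, and put $h_\alpha=h(\phi_\alpha)$. We call $\alpha$ and its elements \emph{minimal} if $h_\alpha=1/a$. There are $b$ minimal orbits.

The $Q$-th power map identifies $T_Q(\A_{F_\alpha})$ with the id\`ele group of $F_\alpha$. For $\chi\in\Xi$ we may therefore define a continuous character of finite order by
\[ \chi_\alpha(y)=\chi\big(\Tr_{F_\alpha/F}\,\phi_\alpha[y]\big)\qquad(y\in\A_{F_\alpha}^*). \]
It is trivial on $F_\alpha^*$, because $\chi$ is trivial on $G_0(F)$. It is unramified outside $S$, by Proposition \ref{p:good}\,(ii). Let $L^S(s,\chi_\alpha)$ be its $L$-function with the factors above $S$ removed.

We recall that this is a rational function of $q^{-s}$ \cite[Chap.~VII]{Wei}. Its poles in $\Re(s)>0$ are simple, and occur at points where $q^{1-s}$ is a root of unity. There is a pole at $s=1$ if and only if $\chi_\alpha=1$.

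\begin{prop}\label{p:euler}
For $\gamma\in\Gamma$ and $\chi\in\Xi$, there is a function $g_{\gamma,\chi}$, holomorphic for $\Re(s)>a/2$, such that
\[ \hat H_\gamma(s;\chi)=g_{\gamma,\chi}(s)\prod_{\alpha\in\mathscr A}L^S(h_\alpha s,\chi_\alpha). \]
\end{prop}

\begin{proof}
Let $v\notin S$. The elements $\phi$ of $\alpha\cap\Phi_v$ correspond to the $F$-embeddings of $F_\alpha$ into $F_v$, that is, to the places $w\mid v$ of $F_\alpha$ of relative degree one. At such a place the local trace is the identity, so $\chi_{\alpha,w}(\pi_v)=\chi_v(\phi[\pi_v])$. In the product
\[ \hat H_v(s;\chi)\prod_{\alpha}\prod_{w\mid v}\big(1-\chi_{\alpha,w}(\pi_v)\,q_w^{-h_\alpha s}\big), \]
the terms of \eqref{e:local} other than $1$ thus cancel against the linear terms coming from these places. Each remaining non-constant term is $O(q_v^{-2\Re(s)/a})$ for $\Re(s)>0$, and the number of terms is bounded. So the product of these expressions over $v\notin S$ converges locally uniformly for $\Re(s)>a/2$.
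\end{proof}

\section{The height zeta function}

Let $\Xi_0$ be the subgroup of those $\chi\in\Xi$ with $\chi_\alpha=1$ for every minimal $\alpha$. Let $\Xi_0^\perp\subset G_0(\A_F)$ be the intersection of their kernels. The following statement completes the proof of Theorem \ref{th:main}.

\begin{thm}\label{th:zeta}
The series $Z(s)$ converges for $\Re(s)>a$ and extends meromorphically to $\Re(s)>a/2$. Its poles lie on the lines $\Re(s)=1/h_\alpha$. Those on $\Re(s)=a$ have order at most $b$, and $q^{a-s}$ is a root of unity at each of them. Moreover,
\[ \Theta:=\lim_{s\to a}(s-a)^bZ(s)=\#\Xi_0\sum_{\gamma\in\Gamma}\ \lim_{s\to a^+}(s-a)^b\int_{\Xi_0^\perp}H(\gamma x)^{-s}\,dx, \]
and this number is positive.
\end{thm}

\begin{proof}
For $\Re(s)>a$, consider the function $y\mapsto\sum_{x\in G_0(F)}H(\gamma(x+y))^{-s}$. The series converges absolutely for almost all $y$ by integrability, hence for all $y$ by invariance under $\mathbf K$. It defines a function on the finite group dual to $\Xi$. Fourier inversion at $y=0$ gives the Poisson formula
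\[ Z(s)=\sum_{\gamma\in\Gamma}\sum_{\chi\in\Xi}\hat H_\gamma(s;\chi). \]
The sum is finite, so the continuation and the description of the poles follow from Proposition \ref{p:euler}. If $\chi\notin\Xi_0$, the pole of $\hat H_\gamma(s;\chi)$ at $a$ has order less than $b$. Summing over $\Xi_0$, we get the formula for $\Theta$ by orthogonality.

It remains to prove positivity. For $v\notin S$, let $n_v$ be the number of minimal elements $\phi$ of $\Phi_v$. The group $\Xi_0^\perp$ contains $\mathbf K$, and it contains $\phi[\pi_v]\in G_0(F_v)$ for each of these $\phi$. For real $s$ with $a<s<a+1$ we therefore have
\[ \int_{\Xi_0^\perp}H(\gamma x)^{-s}\,dx\ \gg\ \prod_{v\notin S}\big(1+n_vq_v^{-s/a}\big)\ \gg\prod_{\alpha\text{ minimal}}\zeta_{F_\alpha}(s/a)\ \gg\ (s-a)^{-b}. \]
The second inequality holds because $n_v$ is the number of places of relative degree one above $v$ in the fields $F_\alpha$ with $\alpha$ minimal.
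\end{proof}

Let $a'<a$ be the largest of $a/2$ and the numbers $1/h_\alpha$ with $\alpha$ not minimal.

\begin{cor}\label{cor:asymp}
There are an integer $\ell\geq1$ and real polynomials $P_i$, for $i\in\Z/\ell\Z$, of degree at most $b-1$, such that for every $\varepsilon>0$
\[ \#\{x\in G(F)\,;\ H(x)=q^d\}=q^{ad}P_{d\bmod\ell}(d)+O\big(q^{(a'+\varepsilon)d}\big)\qquad(d\to\infty). \]
Their coefficients of degree $b-1$ are non-negative, with mean $\Theta(\log q)^b/(b-1)!$.
\end{cor}

\begin{proof}
The function $Z$ is a Laurent series in $T=q^{-s}$, meromorphic for $|T|<q^{-a'}$. Apart from the origin, its poles in this disc have order at most $b$ and are of the form $\zeta q^{-a}$ with $\zeta^\ell=1$, for some $\ell$. Cauchy's formula on a circle of radius slightly less than $q^{-a'}$ gives the expansion. Only the pole with $\zeta=1$ contributes to the mean over the residue classes of $d$. The coefficients of degree $b-1$ are non-negative because the left-hand side is.
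\end{proof}

Corollary \ref{cor:main} follows by summation over $d$.

\subsection{An example}\label{ss:ex}
For $c\in F^*$, let $G_c\subset\G_a^p$ be the wound group with equation $\sum_{i<p}t^ix_i^p=cx_{p-1}$. Let $X$ be its closure in $\PP^p$, and $\cL=\mathcal O(1)$. If $x\in G_c(K)$ has a pole of order $e>0$, the left-hand side has a pole of order greater than $p(e-1)$. This forces $e=1$. By Hensel's lemma, a vector $(a_i/u)$ is the polar part of a point of $G_c(K)$ exactly when
\[ \sum_{i<p}a_i^p(t+u)^i=c\,a_{p-1}u^{p-1}\quad\text{in }\bar k[u]. \]
Comparing leading coefficients gives $a_{p-1}^p=ca_{p-1}$, and each solution of this equation determines the other $a_i$. So $\Phi$ is the Galois module of roots of $T^p-cT$, and $h=1$ on $\Phi\setminus\{0\}$. Thus $a=1$, and $b$ is the number of irreducible factors of $T^{p-1}-c$.

For $c=1$ we find $B(\log B)^{p-2}$, although $\cL$ is anticanonical and the boundary of $X$ is irreducible.

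\section{Regular compactifications}\label{s:reg}

We prove Theorem \ref{th:reg}. Here $G$ is commutative, so $\Phi=\Phi(G)$ by Proposition \ref{p:G0}. Put $n=\dim G$, and let $\omega$ be a non-zero invariant $n$-form on $G$.

As $G$ is affine, the irreducible components $D_\beta$ of $(X\setminus G)_k$ are divisors. They are Cartier, since $X_k$ is regular. Let $\mathscr B$ be the set of those $\beta$ for which $D_\beta$ meets $X^\circ_k$. For $\phi\in\Phi$, put $e_\beta(\phi)=(\phi[u]\cdot D_\beta)$. These are non-negative integers, and they are not all zero when $\phi\neq0$.

\begin{prop}\label{p:reg}
If $\beta\notin\mathscr B$, then $e_\beta=0$ on $\Phi$. If $\beta\in\mathscr B$, then $\omega$ has a simple pole along $D_\beta$, and there is exactly one $\phi_\beta\in\Phi$ with $e_\beta(\phi_\beta)=1$ and $e_{\beta'}(\phi_\beta)=0$ for $\beta'\neq\beta$.
\end{prop}

\begin{proof}
After a finite separable extension, all the $D_\beta$ and all elements of $\Phi$ are defined over $F$. For $S$ large, $X$ has a regular projective model $\cX$ over the $S$-integers. Let $\cD_\beta$ be the closure of $D_\beta$. By \eqref{e:int} and Proposition \ref{p:good}, we may assume that $(x\cdot D_\beta)_v=e_\beta(\phi)$ for $v\notin S$ and $x$ in the coset of $\phi$.

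Since $\cX$ is regular, every point of $\cX(\oo_v)$ passes through the locus where $\cX$ is smooth over the base \cite[\S3.1, Proposition 2]{BLR}. If $\beta\notin\mathscr B$, this locus does not meet $\cD_\beta$, so $e_\beta=0$.

Let $\beta\in\mathscr B$. Denote by $\rho$ the order of the pole of $\omega$ along $D_\beta$, and by $N$ the number of cocharacters with the stated intersection numbers. We compute in two ways the volume, for $|\omega|_v$, of
\[ V_v=\{x\in G(F_v)\,;\ (x\cdot D_\beta)_v=1,\ (x\cdot D_{\beta'})_v=0\text{ for }\beta'\neq\beta\}. \]
For almost all $v$, the reduction of $\cG$ is a connected unipotent group with $q_v^n$ points, and $\cG(\oo_v)$ has volume $1$. So $V_v$ has volume $N$.

On the other hand, the points of $V_v$ reduce to points of $\cD_\beta$ in the smooth locus, and each residue disc contributes at most $q_v^{\rho-n}$. Almost all fibres of $\cD_\beta$ are geometrically irreducible, so they have $(1+o(1))q_v^{n-1}$ points by the Lang--Weil estimate. At all but $O(q_v^{n-2})$ of these points, $\cX$ is smooth over the base, $\cD_\beta$ is regular, and no other component passes.

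At such a point, choose coordinates $y_1,\dots,y_n$ for which the residue disc is $(\pi_v\oo_v)^n$. Modulo the square of the maximal ideal, an equation of $\cD_\beta$ reads $c_0\pi_v+\sum c_iy_i$, where the $c_i$ are not all zero in the residue field. It thus has valuation exactly $1$ on a proportion at least $1-1/q_v$ of the disc. We conclude that
\[ N=(1+o(1))\,q_v^{\rho-1}\qquad(q_v\to\infty), \]
whence $\rho=1$ and $N=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:reg}]
By the proposition, $\Phi\neq0$ if and only if $\mathscr B\neq\emptyset$, that is, $X^\circ\neq G$. The open set $X^\circ$ is stable under $G$. By Proposition \ref{p:div} and the equality $F[G]^*=F^*$, its boundary components form a basis of $\Pic(X^\circ)\otimes\mathbf Q$ and generate the effective cone. They correspond to the Galois orbits in $\mathscr B$.

On $X^\circ_k$ we have $K_{X^\circ}=-\sum_{\beta\in\mathscr B}D_\beta$, and we write $\cL=\sum_{\beta\in\mathscr B}\lambda_\beta D_\beta$. Then $h=\sum\lambda_\beta e_\beta$, and $\lambda_\beta=h(\phi_\beta)>0$. So the minimal cocharacters are exactly the $\phi_\beta$ with $\lambda_\beta$ least. The map $\beta\mapsto\phi_\beta$ is injective and Galois equivariant. Therefore $a=\max_\beta1/\lambda_\beta$, and $b$ is the number of boundary components of $X^\circ$ with coefficient zero in $a\cL+K_{X^\circ}$.
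\end{proof}

\section{Smooth compactifications}\label{s:smooth}

We return to an arbitrary field with $[F:F^p]=p$ and prove Theorem \ref{th:smooth}.

\subsection{The groups $U_Q$}\label{ss:UQ}
In the basis $(t^{i/Q})$, the group $U_Q$ is the complement in $\PP^{Q-1}$ of the hypersurface $\sum_{i<Q}t^ix_i^Q=0$. A morphism $\psi$ from a $k$-variety to $U_Q$ amounts to a line bundle $\psi^*\mathcal O(1)$ together with a trivialization over $k^{1/Q}$.

If the variety is geometrically an affine space, two such trivializations differ by a constant. Then $\psi$ is determined by its line bundle and its value at one $k$-point. In particular $U_Q$ is wound. Note also that
\[ U_Q(K)/U_Q(O)=(K^{1/Q})^*/K^*(O^{1/Q})^*\simeq\Z/Q\Z, \]
the isomorphism being the order of $\sum t^ix_i^Q$. Under Proposition \ref{p:generic}, the class $1$ corresponds to the projection $T_Q\to U_Q$.

\medskip
The condition of Theorem \ref{th:smooth} is sufficient. Indeed, a torsor under a split unipotent group over an affine base is trivial, so $G\simeq(G/G_\spl)\times\A^m$ as a variety. This is a dense open subset of $\prod_i\Res_{F_i/F}\PP^{Q_i-1}\times\PP^m$.

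From now on, $G$ is a unipotent group which is dense and open in a smooth projective variety $X$. Let $D_\beta$ be the components of $(X\setminus G)_k$. Over $\bar k$ we have $D_\beta=Q_\beta\Delta_\beta$, with $\Delta_\beta$ a prime divisor and $Q_\beta$ a power of $p$.

The Picard group is computed as in \cite[\S3]{Alf}. The $\Delta_\beta$ form a basis of $\Pic(X_{\bar k})$, because $G_{\bar k}$ is an affine space. The groups $H^i(\mathcal O)$ are birational invariants of smooth projective varieties over $\bar k$ \cite{CR}, so $H^1(X,\mathcal O_X)=0$. Thus the Picard scheme is \'etale, and $\Pic(X_k)=\Pic(X_{\bar k})$. Let $L_\beta$ be the line bundle on $X_k$ with class $\Delta_\beta$. Then $\Pic(G_k)=\bigoplus_\beta\Z/Q_\beta\Z$ is finite.

\begin{lem}\label{l:psi}
The divisor $\Delta_\beta$ is defined over $k^{1/Q_\beta}$. There is a unique homomorphism $\psi_\beta:G_k\to U_{Q_\beta}$ with $\psi_\beta^*\mathcal O(1)\simeq L_\beta|_{G_k}$. For $x\in G(K)$, the class of $\psi_\beta(x)$ in $\Z/Q_\beta\Z$ is $(x\cdot D_\beta)$.
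\end{lem}

\begin{proof}
Put $Q=Q_\beta$. A section of $L_\beta^{\otimes Q}$ over $k$ with divisor $D_\beta$ is of the form $\sigma^Q$, with $\sigma$ a section of $L_\beta$ over $\bar k$. Write $\sigma=\sum c_ie_i$ in a basis of $H^0(X_k,L_\beta)$. The $e_i^Q$ are defined over $k$, and they are linearly independent over $\bar k$ because $X_{\bar k}$ is reduced. Hence $c_i^Q\in k$, and $\sigma$ is defined over $k^{1/Q}$.

So $\sigma=\sum_{i<Q}t^{i/Q}x_i$ with $x_i\in H^0(X_k,L_\beta)$, and $\sum t^ix_i^Q$ has divisor $D_\beta$. The $x_i$ define a morphism $\psi_\beta:G_k\to U_Q$ with the required line bundle and the required classes. Multiplying $\sigma$ by a constant, we may assume that $\psi_\beta$ preserves the identity. By \ref{ss:UQ}, this determines it.

The elements $y\in G(k)$ whose left translation fixes the class of $L_\beta$ in $\Pic(G_k)$ form a subgroup of finite index, which is Zariski dense. For such $y$, the morphisms $x\mapsto\psi_\beta(yx)$ and $x\mapsto\psi_\beta(y)\psi_\beta(x)$ have the same line bundle and agree at the identity, so they coincide. By density, $\psi_\beta$ is a homomorphism.
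\end{proof}

\begin{lem}\label{l:arcs}
There is a Zariski dense set of closed points $y\in D_\beta$, each of which is the centre of the arc of a point $x\in G(K_{Q_\beta})$ with $(x\cdot D_\beta)=1$ and $(x\cdot D_{\beta'})=0$ for $\beta'\neq\beta$.
\end{lem}

\begin{proof}
Put $Q=Q_\beta$. The variety $\Delta_\beta$ is geometrically integral over the separably closed field $k^{1/Q}$, so its rational points are dense. Hence the points $y\in D_\beta$ with residue field contained in $k^{1/Q}$ are dense. We keep those at which $D_\beta$ is regular and which lie on no other component.

Let $A$ be the local ring of $X_k$ at $y$, and $f$ an equation of $D_\beta$. In the space of absolute differentials $\Omega_{A/\F_p}\otimes_Ak^{1/Q}$, the element $df$ is non-zero because $f\notin\mathfrak m_A^2$ and $\F_p$ is perfect. The element $dt$ is non-zero because $X$ is smooth. So there is a derivation $\delta:A\to k^{1/Q}$ with $\delta(t)=1$ and $\delta(f)\neq0$.

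The map $g\mapsto g(y)+\delta(g)u$ is a ring homomorphism $A\to O_Q/(u^2)$. It is a map of $k$-algebras, since a derivation of $k$ is determined by its value at $t$. By smoothness it lifts to $A\to O_Q$. The image of $f$ has order $1$, so the generic point of this arc is the required $x$.
\end{proof}

\begin{lem}\label{l:gen}
Let $M$ be a wound quotient of $G_k$. Then $M$ is commutative. Moreover, one can choose points $x_\beta$ as in Lemma \ref{l:arcs} such that the cocharacters $\phi_\beta:T_{Q_\beta}\to M$ attached to their images generate $M$.
\end{lem}

\begin{proof}
Suppose first that $M$ is commutative. By Proposition \ref{p:generic}, the image in $M$ of each point given by Lemma \ref{l:arcs} determines an element of the finite set $\Hom_k(T_{Q_\beta},M)$. As $D_\beta$ is irreducible, one element $\phi_\beta$ occurs for a dense set of centres.

Let $M_1$ be the subgroup generated by the images of the $\phi_\beta$. Let $g$ be a regular function on $M/M_1$, pulled back to $G_k$. It takes integral values at the points of class $\phi_\beta$. If it had a pole along $D_\beta$, it would have a pole on every such arc centred in a suitable dense open subset of $D_\beta$. So $g$ is regular on $X_k$, hence constant. As $M/M_1$ is affine, $M=M_1$.

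In general, take a central subgroup $C$ as in \ref{ss:wound}\,(b). By induction on the dimension, $M/C$ is commutative and generated by cocharacters. So $M$ is commutative by Lemma \ref{l:comm}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:smooth}]
Let $M=(G/G_\spl)_k$. The $\psi_\beta$ factor through $M$, because the $U_{Q_\beta}$ are wound. The $\phi_\beta$ of Lemma \ref{l:gen} factor through $U_{Q_\beta}$, because $M$ is unipotent. We obtain homomorphisms
\[ \prod_\beta U_{Q_\beta}\xrightarrow{\ \phi\ }M\xrightarrow{\ \psi\ }\prod_\beta U_{Q_\beta}, \]
of which the first is surjective.

By Lemmas \ref{l:psi} and \ref{l:arcs}, the class of $(\psi_{\beta'}\circ\phi_\beta)[u]$ in $\Z/Q_{\beta'}\Z$ is $1$ if $\beta'=\beta$ and $0$ otherwise. By Proposition \ref{p:generic} and \ref{ss:UQ}, $\psi\circ\phi$ is the identity. Since $\phi$ is surjective and $M$ is smooth, $\phi\circ\psi$ is the identity as well.

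Finally, the uniqueness in Lemma \ref{l:psi} shows that $\Gal(k/F)$ permutes the $\psi_\beta$ as it permutes the $D_\beta$. So $\psi_\beta$ is defined over the field of definition $F_\beta$ of $D_\beta$, and $\psi$ descends to an isomorphism
\[ G/G_\spl\simeq\prod_\beta\Res_{F_\beta/F}\big(U_{Q_\beta}\otimes_FF_\beta\big), \]
where $\beta$ runs over representatives of the Galois orbits.
\end{proof}

The only group of dimension $p-1$ in this list is $U_p$, on whose cocharacters the Galois group acts trivially. So if $c$ is not a $(p-1)$-th power in $F$, the group $G_c$ of \ref{ss:ex} has infinitely many rational points and no smooth compactification.

\begin{thebibliography}{99}

\bibitem{Ach} R.~Achet, \emph{Unirational algebraic groups}, preprint, 2019.

\bibitem{Alf} A.~Alfaraj, \emph{Manin's conjecture for equivariant compactifications of forms of $\G_a^n$}, arXiv:2505.04562.

\bibitem{BM} V.~Batyrev and Yu.~Manin, \emph{Sur le nombre des points rationnels de hauteur born\'ee des vari\'et\'es alg\'ebriques}, Math. Ann. \textbf{286} (1990), 27--43.

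\bibitem{BT} V.~Batyrev and Yu.~Tschinkel, \emph{Manin's conjecture for toric varieties}, J. Algebraic Geom. \textbf{7} (1998), 15--53.

\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Bou} D.~Bourqui, \emph{Fonction z\^eta des hauteurs des vari\'et\'es toriques non d\'eploy\'ees}, Mem. Amer. Math. Soc. \textbf{211} (2011).

\bibitem{CLT1} A.~Chambert-Loir and Yu.~Tschinkel, \emph{Points of bounded height on equivariant compactifications of vector groups, II}, J. Number Theory \textbf{85} (2000), 172--188.

\bibitem{CLT2} A.~Chambert-Loir and Yu.~Tschinkel, \emph{On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. \textbf{148} (2002), 421--452.

\bibitem{CR} A.~Chatzistamatiou and K.~R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

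\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, second edition, Cambridge University Press, 2015.

\bibitem{Oes} J.~Oesterl\'e, \emph{Nombres de Tamagawa et groupes unipotents en caract\'eristique $p$}, Invent. Math. \textbf{78} (1984), 13--88.

\bibitem{OS} O.~Overkamp and T.~Suzuki, \emph{Existence of global N\'eron models beyond semi-abelian varieties}, arXiv:2310.14567.

\bibitem{Pey} E.~Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. \textbf{79} (1995), 101--218.

\bibitem{Ros} Z.~Rosengarten, \emph{Rigidity and unirational groups}, arXiv:2307.04649.

\bibitem{Ser} J.-P.~Serre, \emph{Algebraic groups and class fields}, Springer, 1988.

\bibitem{Wei} A.~Weil, \emph{Basic number theory}, third edition, Springer, 1974.

\bibitem{Wri} D.~Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. (3) \textbf{58} (1989), 17--50.

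\bibitem{Sol} \emph{Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, preprint, arXiv:2612.37749.

\end{thebibliography}

\end{document}
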